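# Almost all hypersurfaces of large degree over a global function field have no rational point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the general type case of the Poonen–Voloch conjecture over every global function field, in every dimension and all sufficiently large degrees. We give an asymptotic formula for the proportion of hypersurfaces with a rational point. In dimension at least 3, it follows that a positive proportion of these hypersurfaces violate the Hasse principle with no Brauer–Manin obstruction. We also prove that 100% of odd hyperelliptic curves of a fixed large genus over $\mathbb F_q(t)$ have only one rational point.

## 1. Introduction

### Previous results

Poonen and Voloch [PV, Conjecture 2.2(i)] conjectured that, for fixed $N\ge2$ and $d>N+1$, 0% of degree $d$ hypersurfaces in $\mathbb P^N$ have a rational point when ordered by height. They worked over $\mathbb Q$, but the conjecture makes sense over any global field. Its Fano counterpart over $\mathbb Q$ was proved by Browning–Le Boudec–Sawin [BLS] and Browning–Zanoli [BZ]. To my knowledge, no case with $d>N+1$ was known over any global field. The closest results are these.

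* For hyperelliptic curves over $\mathbb Q$, the proportion with no unexpected rational point tends to 1 as the genus tends to infinity (Poonen–Stoll [PS], Bhargava [Bh]). Bhargava–Shankar–Wang [BSW] extended the even degree case to global fields of characteristic not 2. These results do not give density 1 in any fixed genus.
* Over complex function fields, Mourougane [Mo] showed that the sections of a general, sufficiently moving family of hypersurfaces of large degree are not Zariski dense.
* For each sufficiently large $p$, Kebekus–Pereira–Smeets [KPS] constructed a simply connected fourfold over some global field of characteristic $p$ whose failure of the Hasse principle is not explained by the Brauer–Manin obstruction. They point out that no smooth general type hypersurface of dimension at least 3 over $\mathbb Q$ was known to violate the Hasse principle.

### New results

Let $C$ be a smooth projective geometrically connected curve of genus $g_0$ over $k=\mathbb F_q$, of characteristic $p$. Let $K=k(C)$, with zeta function $\zeta_K$. A point $x\in\mathbb P^N(K)$ is a morphism $C\to\mathbb P^N$. Put $H_x=x^*\mathcal O(1)$ and $h(x)=\deg H_x$. There are $O(q^{(N+1)m})$ points of height $m$, so
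$$\Phi(d)=\sum_{x\in\mathbb P^N(K)}q^{-d\,h(x)}$$
converges for $d>N+1$. A degree $d$ hypersurface is a point of $\mathbb P^{M-1}(K)$, where $M=\binom{N+d}{N}$, and so it has a height.

**Theorem 1.** For each $N\ge2$ and each prime $p$ there is a $d_0(N,p)$ with the following property. Let $K$ be any global function field of characteristic $p$, and let $d\ge d_0(N,p)$. Among degree $d$ hypersurfaces in $\mathbb P^N_K$ of height $n$, the proportion with a $K$-point is
$$\frac{\zeta_K(M)}{\zeta_K(M-1)}\,\Phi(d)\,q^{\,g_0-1-n}+O(q^{-2n})\qquad(n\to\infty).$$

**Theorem 2.** Let $N\ge4$, and let $d$ be sufficiently large in terms of $N$ and $p$. Over every global function field $K$ of characteristic $p$, a positive proportion of degree $d$ hypersurfaces $X\subset\mathbb P^N_K$ are smooth, geometrically simply connected, and satisfy
$$X(K)=\varnothing,\qquad X(\mathbb A_K)^{\rm Br}=X(\mathbb A_K)\neq\varnothing .$$

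**Theorem 3.** Let $g\ge284$ and $p\nmid 2(2g+1)$. Among the equations
$$y^2=x^{2g+1}+a_4x^{2g-1}+a_6x^{2g-2}+\dots+a_{4g+2},\qquad a_i\in\mathbb F_q[t],\quad\deg a_i\le in,$$
the proportion with a solution in $\mathbb F_q(t)^2$ is $O(q^{-4n/p})$.

In all three theorems $q$ is fixed and need not be large. I do not compute $d_0$. Small degrees, small genera and number fields are not treated.

### Method

The counting scheme resembles that of Han and Park [HP]. They regard objects over $\mathbb F_q(t)$ as points of $\operatorname{Hom}_n(\mathbb P^1,\mathcal P(\vec\lambda))$, and obtain lower order terms by counting pairs (object, automorphism). Fixing the second entry splits the space of pairs into linear sectors, which they count exactly.

We count pairs (hypersurface, rational point), which split similarly. For $K=\mathbb F_q(t)$, their formula for the number of points of $\operatorname{Hom}_m$ [HP, §4] sums the sectors:
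$$\Phi(d)=(1+q+\dots+q^N)\,\frac{1-q^{1-d}}{1-q^{N+1-d}}.$$

The difficulty is that there are now infinitely many sectors, and most of them do not have the expected codimension. The main new step is Proposition 7. It says that, apart from a negligible set of equations, passing through $x$ imposes $\gg d\,h(x)$ linear conditions.

Several ideas are borrowed. Using jets to bound heights goes back to Manin and Grauert. Degenerating to Fermat-type equations, mapping to a Grassmannian and using openness is Brotbek's strategy [Br]. Randomizing derivatives by adding $p$-th powers is due to Poonen [Po]. Section 5 uses a form of Ekedahl's sieve. The auxiliary differential polynomial in Section 6 is in the style of Kolchin and Osgood.

We repeatedly use the following standard estimate.

**Grid bound.** Let $V\subset\mathbb A^u$ be closed of codimension at least $c$ over a field, and let $\mathcal S$ be a finite subset of that field. The proportion of $\mathcal S^u$ lying in $V$ is at most $(\deg V)|\mathcal S|^{-c}$.

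Here $\deg V$ is the sum of the degrees of the geometric components. For the proof, slice each component by the values of a nonconstant coordinate, and use Bézout's theorem and induction on dimension.

## 2. An open condition on jets of equations

Let $S_j$ be the space of forms of degree $j$ in $N+1$ variables over $\mathbb F_p$. We extend scalars without comment.

Fix a power $P\ge N$ of $p$, and put $c=2P$ and $\delta=N^2+c$. Every large $d$ can be written as
$$d=\varepsilon+Pe,\qquad e=\delta r,\qquad (N+1)P\le\varepsilon<(N+1)P+P\delta .$$
There are finitely many possible $\varepsilon$. We fix one and take $r$ large; in particular $Pr>\varepsilon$. A quantity is called **uniform** if it depends only on $N,p,\varepsilon$, and not on $r$.

Put $T=\mathbb F_p[\tau]/(\tau^N)$ and $W=S_\varepsilon\otimes T$. A *jet* is a vector $\xi\in T^{N+1}$, over any field, with at least one unit coordinate. Evaluation at $\xi$ is a surjection $W\to T$. It defines a point $\gamma(\xi)$ in the Grassmannian of $N$-dimensional quotients of $W$.

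Let $Y$ be the closure of the image of the morphism $\xi\mapsto\gamma(\xi)$. Multiplying $\xi$ by a unit of $T$ does not change $\gamma(\xi)$, so $\dim Y\le N^2$. Let $E$ be the tautological rank $N$ quotient bundle on $Y$. The line bundle $A=\det E$ is very ample.

An element $f\in S_j\otimes W$ defines a section of $E\boxtimes\mathcal O(j)$ on $Y\times\mathbb P^N$. We write $Z_0,\dots,Z_N$ for the coordinates on this $\mathbb P^N$. Let $V_f$ be the zero scheme of $f$, and call $f$ **finite** if the projection $\pi:V_f\to Y$ is finite. This is an open condition, because $Y$ is proper.

For finite $f$, the $N$ local equations form a regular sequence on every fibre. Hence the Koszul complex of $f$ resolves $\mathcal O_{V_f}$, and the universal zero scheme is finite and flat over $\{f\text{ finite}\}\times Y$. Thus the sheaves
$$\mathcal K_{f,u}=\pi_*\mathcal O_{V_f}(-u)$$
form a flat family of vector bundles on $Y$, for each integer $u$.

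**Lemma 4.** There is a $c$-dimensional subspace $\Lambda\subset S_\delta\otimes W$ over $\overline{\mathbb F}_p$ whose nonzero elements are all finite.

*Proof.* For $\gamma\in Y$, the map $S_\delta\otimes W\to S_\delta\otimes E_\gamma\cong S_\delta^N$ is surjective. If $(G_1,\dots,G_N)\in S_\delta^N$ has infinitely many common zeros, then some $G_i$ vanishes on a positive-dimensional component of $\{G_1=\dots=G_{i-1}=0\}$. This imposes at least $\delta+1$ conditions on $G_i$, since any $\delta+1$ distinct points impose independent conditions on $S_\delta$.

Letting $\gamma$ vary, the non-finite elements form a closed cone of codimension at least $\delta+1-N^2>c$. A general $\Lambda$ meets this cone only at $0$. ∎

Recall that a sheaf $\mathcal G$ on $Y$ is *0-regular* if $H^i(Y,\mathcal G\otimes A^{-i})=0$ for all $i>0$. Such a sheaf is globally generated, by Mumford's theorem. By Serre vanishing in flat families, there is a uniform $\kappa>0$ such that:

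* **(a)** $\mathcal K_{G,u}\otimes A^\kappa$ is 0-regular for all $G\in\Lambda\setminus0$ and $1\le u\le N+1$;
* **(b)** $H^i(Y,\bigwedge^lE^\vee\otimes A^\kappa)=0$ for all $i>0$ and $l\geq0$.

Call $f\in S_e\otimes W$ **good** if it is finite and $\mathcal K_{f,r}\otimes A^\kappa$ is 0-regular. By semicontinuity this is an open condition. It is invariant under scaling.

We transfer this condition to $S_d\otimes T$. Since $\varepsilon\ge(N+1)P$, every monomial of degree $d$ factors as $X^{PI}X^J$ with $|I|=e$ and $|J|=\varepsilon$. Choose one factorization for each monomial. If there is one with all entries of $I$ divisible by $r$, choose that one; it is unique because $\varepsilon<Pr$. Sending the monomial to $Z^I\otimes X^J$ defines a $T$-linear map
$$\sigma:S_d\otimes T\to S_e\otimes W,\qquad\text{with}\quad \sigma(F)(X^P;X)=F(X).$$
Powers of vectors are taken coordinatewise. Let $B\subset S_d\otimes T$ be the closed cone on which $\sigma(F)$ is not good.

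**Lemma 5.** The cone $B$ has codimension at least $c$.

*Proof.* Let $G\in\Lambda\setminus0$ and $f=G(Z^r;X)$. Then $V_f$ is the preimage of $V_G$ under the finite map $\varphi:Z\mapsto Z^r$, so $f$ is finite.

The polynomial ring in the $Z_i$ is free over the polynomial ring in the $Z_i^r$, with basis the monomials $Z^J$ for $0\le J_i<r$. Therefore
$$\varphi_*\mathcal O(-r)=\bigoplus_{0\le J_i<r,\ \ r\,\mid\,|J|}\mathcal O(-1-|J|/r).$$
Thus $\mathcal K_{f,r}$ is a direct sum of bundles $\mathcal K_{G,u}$ with $1\le u\le N+1$. By (a), $f$ is good.

By construction $f=\sigma(G(X^{Pr};X))$. So $B$ meets the $c$-dimensional space $\{G(X^{Pr};X):G\in\Lambda\}$ only at $0$. Since $B$ is a cone, the lemma follows. ∎

The spaces
$$U=H^0(Y,A^\kappa),\qquad U'=H^0(Y,E^\vee\otimes A^\kappa)$$
are uniform, and there is a natural pairing $\langle\ ,\ \rangle:U'\otimes W\to U$. Put $b=Ne$ and $a=b+r$.

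**Lemma 6.** Let $f$ be good over a field $K$, and let $(\gamma,z)\in V_f(K)$. There are $s_i\in U\otimes S_b$ and $v_{ij}\in U'\otimes S_{a+b-e}$ over $K$, for $0\le i,j\le N$, such that
$$Z_j^as_i-Z_i^as_j=\langle v_{ij},f\rangle$$
and $s_i(\gamma,z)\ne0$ for some $i$.

*Proof.* Twist the Koszul resolution by $A^\kappa\boxtimes\mathcal O(m)$, where $m\ge Ne$. By (b) and the Künneth formula, its terms have no higher cohomology. Hence
$$U'\otimes S_{m-e}\xrightarrow{\langle\cdot,f\rangle}U\otimes S_m\longrightarrow H^0(V_f,A^\kappa(m))\longrightarrow0$$
is exact.

The bundle $\mathcal K_{f,r}\otimes A^\kappa$ is globally generated and $\pi$ is finite. So $A^\kappa(-r)$ is globally generated on $V_f$. Choose a section $s$ that is nonzero at $(\gamma,z)$. Use the sequence with $m=b$ to lift $Z_i^as$ to $s_i$. The sequence with $m=a+b$ then supplies the $v_{ij}$. ∎

## 3. The number of conditions imposed by a point

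In Sections 3–5, implied constants may depend on $K,N,d$ only.

Fix a separating element $t\in K$. There is a unique $k$-algebra homomorphism
$$D:K\to K\otimes T$$
that lifts the identity and sends $t$ to $t+\tau$. Since $P\ge N$, it satisfies $D(u^P)=u^P$.

Fix a finite set $\Sigma$ of places that generates $\operatorname{Pic}C$ and contains the poles and ramification points of $t$. We represent each line bundle as $L=\mathcal O(\Delta)\subset K$, with $\Delta$ supported on $\Sigma$. There is a fixed effective divisor $R$ such that
$$D(L)\subset L(R)\otimes T\quad\text{for all such }L.\tag{1}$$
Indeed, outside $\Sigma$ the map $t$ is étale, so $D$ preserves integrality. At a place in $\Sigma$ with uniformizer $\varpi$, we have
$$Du=\sum_{i<N}\partial_\varpi^{(i)}(u)\,(D\varpi-\varpi)^i,$$
and the Hasse derivative $\partial_\varpi^{(i)}$ lowers valuations by at most $i$.

Let $n=\deg L\ge 2g_0$. Call $F\in S_d\otimes H^0(L)$ **good** if $DF\notin B$, where $D$ is applied to the coefficients. For $x\in\mathbb P^N(K)$, put
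$$\rho_x(j)=\operatorname{rank}_k\bigl(S_j\otimes H^0(L)\to H^0(L\otimes H_x^j)\bigr).$$
A uniformly random $F$ vanishes at $x$ with probability $q^{-\rho_x(d)}$.

**Proposition 7.** There is a uniform $\eta>0$ such that the following holds once $r$ exceeds a uniform bound. If some good $F\in S_d\otimes H^0(L)$ vanishes at $x\in\mathbb P^N(K)$, then
$$\rho_x(d)\ge\eta\,d\,h(x)-O(1).$$

*Proof.* Choose coordinates for $x$ in $K$, and put
$$f=\sigma(DF),\qquad \xi=Dx,\qquad\gamma=\gamma(\xi),\qquad z=x^P.$$
Then
$$0=D(F(x))=f(\xi^P;\xi)=f(z;\xi),$$
so $(\gamma,z)\in V_f(K)$. We extend $\gamma$ to a morphism $C\to Y$.

*Step 1: the height of $\gamma$.* The Plücker coordinates of $\gamma$ are the $N\times N$ minors formed from the vectors $\tau^iD(x^J)$ with $|J|=\varepsilon$. Scaling $x$ by $u\in K^\times$ multiplies them by $u^{N\varepsilon}$, the determinant of multiplication by $D(u)^\varepsilon$. They are therefore rational sections of $H_x^{N\varepsilon}$.

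At each place we may compute them using primitive integral coordinates for $x$. By (1) for $\mathcal O_C$, they are regular sections of $H_x^{N\varepsilon}(NR)$. Hence
$$\deg\gamma^*A\le N\varepsilon\,h(x)+O(1).\tag{2}$$

*Step 2: the growth of $\rho_z$.* Multiplication by a nonzero coordinate shows that $\rho_z$ is nondecreasing and that $\rho_z(e)\le\rho_x(d)$.

Choose a basis $(\ell_i)$ of $H^0(L)$. For each $j$, order the pairs $(i,J)$ with $|J|=j$ lexicographically. Call $(i,J)$ *standard* if $\ell_iz^J$ is not a $k$-linear combination of the earlier such products. There are $\rho_z(j)$ standard pairs of degree $j$. If $(i,J)$ is not standard, then neither is $(i,J+J')$ for any $J'\ge0$.

Let $\lambda=2N+1$. The map $(i,J)\mapsto(i,\lfloor J/\lambda\rfloor)$ sends standard pairs of degree $\lambda e$ to standard pairs of degree between $e-N$ and $e$. Its fibres have size at most $\lambda^{N+1}$. Since $a+b\le\lambda e$, we obtain
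$$\rho_z(a+b)\le (N+1)\lambda^{N+1}\rho_x(d).\tag{3}$$

*Step 3: a bundle with small $H^1$.* Let $I_j\subset S_j\otimes H^0(L)$ be the kernel of evaluation at $z$. Let $\mathcal I_j\subset S_j\otimes L$ be the saturation of the subsheaf generated by $I_j$. Put
$$\mathcal R_j=(S_j\otimes L)/\mathcal I_j .$$
Multiplication by $Z_i$ induces maps $\mathcal R_j\to\mathcal R_{j+1}$. Evaluation at $z$ induces $\mathcal R_j\to H_z^j\otimes L$.

The bundle $\mathcal I_j$ is generically generated by global sections. It therefore contains a trivial subsheaf of full rank, and $h^1(\mathcal I_j)\le g_0\dim S_j$. Consequently
$$h^0(\mathcal R_{a+b})\le\rho_z(a+b)+O(1).\tag{4}$$

By (1), the coefficients of $f$ lie in $H^0(L(R))$. The formula
$$\Psi(s,v)=\bigl(Z_j^as_i-Z_i^as_j-\langle v_{ij},f\rangle\bigr)_{i,j}$$
thus defines a morphism of bundles on $C$, from
$$\mathcal U=(U\otimes\mathcal R_b)^{\oplus(N+1)}\oplus\bigl(U'\otimes\mathcal R_{a+b-e}\otimes L^{-1}(-R)\bigr)^{\oplus(N+1)^2}$$
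to $(U\otimes\mathcal R_{a+b})^{\oplus(N+1)^2}$.

The bundle $\mathcal U$ is a quotient of a sum of $O(1)$ copies of $L$ and $\mathcal O(-R)$, so $h^1(\mathcal U)=O(1)$. For $\mathcal N=\ker\Psi$, the long exact sequence, (3) and (4) give
$$h^1(\mathcal N)\le h^0(\operatorname{im}\Psi)+h^1(\mathcal U)\le c_1\rho_x(d)+O(1).\tag{5}$$
Here $c_1=(N+1)^3\lambda^{N+1}\dim U$ is uniform.

*Step 4: a negative quotient of $\mathcal N$.* Since $f$ vanishes at $(\gamma,z)$, every local section $(s,v)$ of $\mathcal N$ satisfies
$$z_j^as_i(\gamma,z)=z_i^as_j(\gamma,z).$$
The sections $z_i$ generate $H_z$. So the ratios $s_i(\gamma,z)/z_i^a$ glue to give a morphism
$$\mathcal N\to\mathcal M:=\gamma^*A^\kappa\otimes H_z^{-r}\otimes L .$$
By Lemma 6 it is nonzero at the generic point. Its cokernel is therefore torsion, and it is surjective on $H^1$. Riemann–Roch and (2) give
$$h^1(\mathcal N)\ge-\deg\mathcal M-1\ge(Pr-\kappa N\varepsilon)\,h(x)-n-O(1).$$

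Finally, $\rho_x(d)\ge h^0(L)=n+1-g_0$, and $Pr-\kappa N\varepsilon\ge d/(2\delta)$ once $r$ exceeds a uniform bound. Comparing with (5) proves the proposition with $\eta=1/(2\delta(c_1+1))$. ∎

**Lemma 8.** A uniformly random $F\in S_d\otimes H^0(L)$ is good with probability $1-O(q^{-2n})$.

*Proof.* Let $\Delta'=\lfloor\Delta/P\rfloor-(t)_\infty$ and $\mathcal S=\{u^P:u\in H^0(\mathcal O(\Delta'))\}$. Then $|\mathcal S|\gg q^{n/P}$, and $t^i\mathcal S\subset H^0(L)$ for $0\le i<P$.

We may sample $F$ as $F_*+\sum_{i<P}t^iF_i$. Here $F_*$ is uniformly random, and the coefficients of the $F_i$ are chosen independently and uniformly from $\mathcal S$. Then
$$DF=DF_*+\sum_{i<P}(t+\tau)^iF_i .$$
The $K$-linear map $(F_i)\mapsto\sum(t+\tau)^iF_i$ is surjective onto $S_d\otimes T\otimes K$, because $P\ge N$.

For fixed $F_*$, Lemma 5 shows that the condition $DF\in B$ defines a translate of a fixed closed set of codimension at least $2P$. By the grid bound, it holds with probability $O(|\mathcal S|^{-2P})=O(q^{-2n})$. ∎

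## 4. Proof of Theorem 1

Choose $d_0$ so that, for every $d\ge d_0$, Proposition 7 applies, $\eta d\ge N+5$, and $d\ge2N+4$. This choice depends only on $N$ and $p$. Let $n\ge4g_0$, and let $F\in S_d\otimes H^0(L)$ be uniformly random.

**Points of large height.** By Lemma 8 and Proposition 7, the probability that $F$ has a zero of height greater than $n/2$ is
$$\ll q^{-2n}+\sum_{m>n/2}q^{(N+1-\eta d)m}\ll q^{-2n}.$$

**One point of small height.** Let $h(x)=m\le n/2$. The kernel of the surjection $S_d\otimes L\to H_x^d\otimes L$ is a quotient of a sum of copies of $L\otimes H_x^{-1}$, by means of the forms $(x_iX_j-x_jX_i)X^J$. Since $n-m\ge 2g_0$, this kernel has no $H^1$. Therefore
$$\rho_x(d)=n+dm+1-g_0 .$$

**Two points of small height.** Let $x'\ne x$. Choose $\ell=x_iX_j-x_jX_i$ and a variable $X_l$, both nonzero at $x'$. The forms $u\ell X_l^{d-1}$ with $u\in H^0(L\otimes H_x^{-1})$ vanish at $x$. They vanish at $x'$ only when $u=0$. So $x'$ imposes at least $n-m+1-g_0$ further conditions, and
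$$\Pr\bigl(F(x)=F(x')=0\bigr)\ll q^{-2n-(d-1)m}.$$
The sum over pairs with $h(x')\le h(x)\le n/2$ is $O(q^{-2n})$, because $d-1>2(N+1)$.

Bonferroni's inequalities now give
$$\Pr\bigl(F\text{ has a zero in }\mathbb P^N(K)\bigr)=\Phi(d)\,q^{g_0-1-n}+O(q^{-2n}).\tag{6}$$

**Exact height.** By (6), the number of nonzero forms in $S_d\otimes H^0(L)$ with a zero is
$$\alpha(L)=\Phi(d)\,q^{(M-1)(n+1-g_0)}+O(q^{(M-2)n}).$$
This estimate holds trivially for $n<4g_0$, including negative $n$. By Möbius inversion over the base divisor, the number of such forms whose coefficients have no common zero on $C$ is
$$\sum_{\mathfrak b\ge0}\mu(\mathfrak b)\,\alpha(L(-\mathfrak b))=\frac{\Phi(d)\,q^{(M-1)(n+1-g_0)}}{\zeta_K(M-1)}+O(q^{(M-2)n}).$$
In the same way, the number of all forms whose coefficients have no common zero is
$$\frac{q^{M(n+1-g_0)}}{\zeta_K(M)}+O(q^{(M-1)n}).$$
Hypersurfaces of height $n$ correspond to classes $L\in\operatorname{Pic}^nC$ together with such a form modulo $k^\times$. Summing over $L$ and dividing proves Theorem 1. ∎

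## 5. Proof of Theorem 2

Again let $F\in S_d\otimes H^0(L)$ be uniformly random. By (6) and the grid bound, with probability $1-O(q^{-n})$ it defines a smooth hypersurface with no $K$-point.

**Local points.** Call a place $v$ *obstructed* if the reduction $F_v$ has no nonsingular zero over the residue field $k_v$. Put $q_v=|k_v|$. If no place is obstructed, then $F$ has height exactly $n$, and it is everywhere locally soluble by Hensel's lemma. We show that this event has positive limiting probability.

Let $\Xi\subset S_d$ be the closed cone of geometrically reducible forms, including $0$. Its dimension is at most $N+\dim S_{d-1}$. As $N\ge4$, for large $d$ its codimension $w$ satisfies
$$w\ge\binom{N+d-1}{N-1}-N>3(d-1)^2 .$$
By the Lang–Weil estimate, if $q_v$ is large and $v$ is obstructed, then $F_v\in\Xi$. So the proportion $\beta_v$ of obstructed reductions is $O(q_v^{-w})$. The form $X_0^{d-1}X_1$ shows that $\beta_v<1$ for every $v$. Hence $\prod_v(1-\beta_v)>0$.

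Let $\Theta(F)$ be the discriminant of the ternary form $F(X_0,X_1,X_2,0,\dots,0)$. It has degree $3(d-1)^2$ and vanishes on $\Xi$. With probability $1-O(q^{-n})$ we have $\Theta(F)\ne0$. In that case $F_v\in\Xi$ forces $\deg v\le3(d-1)^2n$.

By Riemann–Roch, the image of $H^0(L)$ in the fibre at $v$ has at least $\min(q_v,q^{n+1-2g_0})$ elements. The grid bound gives $\Pr(F_v\in\Xi)\ll q_v^{-w}+q^{-wn}$. For large $m$, the probability that some place of degree greater than $m$ is obstructed is therefore
$$\ll\sum_{\deg v>m}q_v^{-w}+q^{(3(d-1)^2-w)n}+q^{-n}.$$
For fixed $m$ and large $n$, the reductions at the places of degree at most $m$ are independent and uniformly distributed. Let $n\to\infty$ and then $m\to\infty$. The probability that no place is obstructed tends to $\prod_v(1-\beta_v)>0$.

**The Brauer group.** Let $X$ be a smooth hypersurface of dimension at least 3, and let $\bar X=X_{\bar K}$. By the Lefschetz theorems, $\bar X$ is simply connected, $\operatorname{Pic}\bar X=\mathbb Z\cdot\mathcal O(1)$, and $\operatorname{Br}\bar X$ has no torsion prime to $p$.

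We recall the standard argument for the $p$-torsion. The Euler and conormal sequences give $h^0(\Omega^1)=0$ and $h^1(\Omega^1)=1$. Also $h^1(\mathcal O)=h^2(\mathcal O)=0$. Write $\mathcal Z^1$ and $\mathcal B^1$ for the sheaves of closed and exact one-forms, and $\mathsf C$ for the Cartier operator.

The sequence $0\to\mathcal O\to\mathcal O\to\mathcal B^1\to0$, whose first map is Frobenius, gives $H^1(\mathcal B^1)=0$. So the $p^{-1}$-linear map $\mathsf C:H^1(\mathcal Z^1)\to H^1(\Omega^1)$ is injective, and $\dim H^1(\mathcal Z^1)\le1$. It follows that
$$H^1_{\text{ét}}(\bar X,\Omega^1_{\log})=\ker\bigl(1-\mathsf C:H^1(\mathcal Z^1)\to H^1(\Omega^1)\bigr)$$
has at most $p$ elements. This group is an extension of $(\operatorname{Br}\bar X)[p]$ by $\operatorname{Pic}\bar X/p=\mathbb Z/p$. Hence $\operatorname{Br}\bar X=0$.

Since $H^1(X,\mathcal O)=0$, the map $\operatorname{Br}X_{K^{\rm sep}}\to\operatorname{Br}\bar X$ is injective [CTS, §5.2]. The Hochschild–Serre sequence and $H^1(K,\mathbb Z)=0$ now show that $\operatorname{Br}K\to\operatorname{Br}X$ is surjective. Thus $X(\mathbb A_K)^{\rm Br}=X(\mathbb A_K)$. ∎

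## 6. Proof of Theorem 3

We reset notation. Let $K=k(t)$, $d=2g+1$ and $j=\lceil d/4\rceil$. Let $\mathcal F_n$ be the set of polynomials $f(X)$ on the right side of the equation in Theorem 3. Their coefficients have degree at most $2dn$. A prime denotes $d/dt$, and $f_t,f_X$ are partial derivatives.

**Step 1: a generic condition.** Call $f$ *good* if it is separable and the elements $X^a\theta^b$, for $0\le a<j$ and $0\le b\le3$, span $K[X]/(f)$. Here $\theta=-f_t/f_X$. This is an open condition on the coefficients of the pair $(f,f_t)$, regarded as independent variables.

To see that it is nonempty, consider $d$ points $(\alpha_i,\theta_i)$ in the plane over $\bar k$. We require that the $\alpha_i$ be distinct and that the above monomials span the functions on these points. Both conditions are open and nonempty; for the second, take a subset of a $j\times4$ grid. Both are invariant under translation. Since $p\nmid d$, we may also arrange that $\sum\alpha_i=\sum\theta_i=0$. The pair
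$$f=\prod_i(X-\alpha_i),\qquad f_t=-\sum_i\theta_i\,\frac{f}{X-\alpha_i}$$
then has the required shape and satisfies the condition.

Now add $u^p+tv^p$ to each $a_i$, with independent random polynomials $u,v$ of degree less than $4n/p$. This preserves the uniform distribution on $\mathcal F_n$. It changes $(a_i,a_i')$ by $(u^p+tv^p,v^p)$, an invertible linear function of $(u^p,v^p)$. By the grid bound, $f$ is good with probability $1-O(q^{-4n/p})$.

**Step 2: an auxiliary polynomial.** Suppose that $f$ is good and $f(x)=y^2\ne0$, with $x,y\in K$. Since $X-x$ is invertible modulo $f$, there is a polynomial $R(X,W)$ of bidegree at most $(j-1,3)$ with $(X-x)R(X,\theta)=1$ modulo $f$.

The polynomial $Q=(X-x)R-1$ is divisible by $W-\theta$ modulo $f$. Hence
$$Q=uf+v\,(f_t+Wf_X),\tag{7}$$
where $u$ and $v$ have bidegrees at most $(d-1,3)$ and $(d-1,2)$. Moreover $\deg_XQ\le j$ and $Q(x,x')\ne0$.

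For $u,v$ of these bidegrees, the requirement that (7) have $X$-degree at most $j$ is a system of at most $4(2d-1-j)\le7d-4$ homogeneous linear equations. Its coefficients are polynomials in $t$ of degree at most $2dn$. By Cramer's rule, its solution space is spanned by polynomial vectors of degree at most $(7d-4)\cdot2dn$. At least one of them has $Q(x,x')\ne0$. We may therefore assume that $u,v,Q\in k[t][X,W]$ have $t$-degree at most $14d^2n$.

**Step 3: a height bound.** Write $x=x_1/x_0$ and $y=y_1/y_0$ in lowest terms. Since $f$ is monic, $y_0^2$ is a constant multiple of $x_0^d$. By (7),
$$Q(x,x')=y\,\bigl(u(x,x')\,y+2v(x,x')\,y'\bigr).\tag{8}$$
So $y_1$ divides the nonzero polynomial $x_0^{j+6}Q(x,x')$. Writing $\deg=-\operatorname{ord}_\infty$ on $K$, we obtain
$$(d/2-j-6)\deg x_0+\deg y\le\deg Q(x,x').$$
Note that $d/2-j-6\ge d/5$, as $d\ge135$. There are two cases.

* Suppose $\deg x>2n$. Then $\deg y=(d/2)\deg x$ and $\deg Q(x,x')\le14d^2n+(j+3)\deg x$. Hence $h(x)=\deg x_0+\deg x\le70dn$.
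* Suppose $\deg x\le2n$. Estimating $Q(x,x')$ both directly and by (8) gives
$$\deg Q(x,x')\le14d^2n+2n(d+2)+\min(0,2\deg y).$$
The minimum is at most $\deg y$. Hence $h(x)\le\deg x_0+2n\le71dn$.

If instead $f(x)=0$, then $x$ is a polynomial of degree at most $2n$. So for good $f$, every solution satisfies $h(x)\le71dn$.

**Step 4: counting.** Fix $x$ of height $h\le71dn$. As $f$ varies over $\mathcal F_n$, the polynomial $x_0^{d+1}f(x)$ is uniformly distributed on an affine subspace of $k[t]$. Its elements have degree $O(n)$. Let $\rho$ be its dimension.

We may add to $f$ any polynomial of $X$-degree at most $g$ and $t$-degree at most $dn$. By Gauss's lemma, those vanishing at $x$ are the multiples of $x_0X-x_1$ in $k[t][X]$. Thus
$$\rho\ge(g+1)(dn+1)-g\max(0,dn+1-h)\ge dn+\frac{gh}{71}\ge dn+4h,$$
where the last inequality uses $g\ge284$.

Suppose the affine subspace contains $s$ squares. By the divisor bound, a nonzero polynomial of degree $O(n)$ is a difference of two squares in at most $q^{o(n)}$ ways. Therefore $s(s-1)\le q^{\rho+o(n)}$, and
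$$\Pr\bigl(f(x)\text{ is a square}\bigr)\le q^{-\rho/2+o(n)}\le q^{-dn/2-2h+o(n)}.$$
There are at most $q^{2h+2}$ elements $x$ of height $h$. Summing over $h\le71dn$ gives at most $q^{-dn/2+o(n)}$. Together with Step 1, this proves Theorem 3. ∎

The same bound holds for isomorphism classes of $\mathbb F_q$-points of Han and Park's stack $\operatorname{Hom}_n(\mathbb P^1,\mathcal P(4,6,\dots,4g+2))$. These classes are $k^\times$-orbits in $\mathcal F_n$, and by [HP, §4] their number is $\gg|\mathcal F_n|$.

## References

[Bh] M. Bhargava, *Most hyperelliptic curves over $\mathbb Q$ have no rational points*, arXiv:1308.0395.

[BSW] M. Bhargava, A. Shankar, X. Wang, *Geometry-of-numbers methods over global fields II: Coregular representations*, arXiv:2604.16978.

[Br] D. Brotbek, *On the hyperbolicity of general hypersurfaces*, Publ. Math. IHÉS 126 (2017).

[BLS] T. Browning, P. Le Boudec, W. Sawin, *The Hasse principle for random Fano hypersurfaces*, Ann. of Math. 197 (2023).

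[BZ] T. Browning, A. Zanoli, *99.99% of cubic surfaces have a rational point*, arXiv:2611.33932.

[CTS] J.-L. Colliot-Thélène, A. Skorobogatov, *The Brauer–Grothendieck group*, Springer, 2021.

[HP] C. Han, J.-Y. Park, *Enumerating odd-degree hyperelliptic curves and abelian surfaces over $\mathbb P^1$*, arXiv, February 2020.

[KPS] S. Kebekus, J. V. Pereira, A. Smeets, *Failure of the Brauer–Manin principle for a simply connected fourfold over a global function field, via orbifold Mordell*, arXiv:1905.02795.

[Mo] C. Mourougane, *Families of hypersurfaces of large degree*, arXiv:0910.1435.

[Po] B. Poonen, *Bertini theorems over finite fields*, Ann. of Math. 160 (2004).

[PS] B. Poonen, M. Stoll, *Most odd degree hyperelliptic curves have only one rational point*, Ann. of Math. 180 (2014).

[PV] B. Poonen, J. F. Voloch, *Random Diophantine equations*, in *Arithmetic of higher-dimensional algebraic varieties*, Progr. Math. 226, Birkhäuser, 2004.
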